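\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[One-dimensional symmetry for a functional of oscillation type]{One-dimensional symmetry of phase transitions\\ for a nonlocal functional of oscillation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
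We study entire minimizers of the phase transition energy in which the gradient is replaced by the oscillation on balls of a fixed radius $r$.

We prove the analogue of Savin's theorem on the conjecture of De Giorgi: for every $r>0$, in dimension at most seven, a minimizer is either a pure phase or a minimal heteroclinic connection in one direction. The same holds in dimension eight for monotone minimizers, and in any dimension for asymptotically flat ones. The Allen-Cahn and pendulum potentials are included.

The minimizers of this energy can be discontinuous, and the strong maximum principle fails. Our proof needs no regularity of the minimizers and no uniqueness or nondegeneracy of the heteroclinic.

We also construct, for potentials with steep wells, minimizers in dimension eight and higher which are not one-dimensional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

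The coexistence of two phases is classically described by the energy
\begin{equation}\label{AC}
\int \frac{|\nabla u|^2}{2}+W(u)\,dx,
\end{equation}
where $W$ is a double well potential vanishing at $\pm1$. If $g$ is the heteroclinic orbit of $\ddot g=W'(g)$ and $\nu$ is a unit vector, then $g(x\cdot\nu)$ is a local minimizer of \eqref{AC}. At large scales the interface of any minimizer is area minimizing \cite{Mo,CC}, and entire area minimizing boundaries are flat up to dimension seven. In line with a conjecture of De Giorgi \cite{DG}, Savin \cite{S1} proved that in these dimensions there are no other nonconstant local minimizers with values in $[-1,1]$. This fails from dimension eight on \cite{LWW}. Different proofs are given in \cite{S2,Wa}, and extensions to the $p$-Laplacian and to fractional operators in \cite{VSS,DSV,S3}. For the classical equation, a proof of the conjecture in dimension eight has recently been announced in \cite{OAI}.

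\medskip

Cesaroni, Dipierro, Novaga and Valdinoci \cite{CDNV} introduced a version of \eqref{AC} in which the derivative is replaced by the oscillation on intervals of fixed length. Terms of this kind come from image processing and from nonlocal geometric flows, see \cite{BKLMP,CMP,CDNV2,CDNV3}. The main results of \cite{CDNV} concern functions of one variable: minimal heteroclinic connections exist, they are monotone, and they can be piecewise constant.

In this article we show that these connections are the only transitions that the energy admits in $\R^n$ when $n\le7$. To our knowledge, no classification was available even in the plane. The proofs known for \eqref{AC} do not carry over, for the following reasons:
\begin{itemize}
\item minimizers need not be continuous, and two distinct ordered minimizers can agree on open sets, so there is no strong maximum principle and no Harnack inequality;
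\item the energy is not differentiable, and there is no linearized equation or monotonicity formula at our disposal;
\item a step profile has no slope, so translating it gives no room to absorb errors;
\item for general $W$ the one-dimensional profile is not known to be unique or nondegenerate.
\end{itemize}

\subsection{Main assumptions}

Let $n\ge2$, $r>0$ and $p\ge1$. For a measurable $u:\R^n\to[-1,1]$ we set
\begin{equation}\label{ENERGY}
\E_\Omega(u):=\frac1{p\,r^p}\int_\Omega\Big(\osc_{B_r(x)}u\Big)^p\,dx+\int_\Omega W(u(x))\,dx,
\end{equation}
where $\osc:=\sup-\inf$. The functional of \cite{CDNV} corresponds to $p=2$. We call $u$ a \emph{local minimizer} if $\E_{B_{R+r}}(u)\le\E_{B_{R+r}}(v)$ for every $R>0$ and every $v:\R^n\to[-1,1]$ equal to $u$ outside $B_R$.

Throughout the paper we assume that, for some $C_W\geq1$,
\begin{equation}\label{W}
W\in C([-1,1])\qquad\text{and}\qquad C_W^{-1}(1-s^2)^p\le W(s)\le C_W(1-s^2).
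\end{equation}
For $p=2$ this includes $\frac14(1-s^2)^2$, $\frac1\pi(1+\cos\pi s)$ and $1-s^2$. We do not require $W$ to be even or differentiable.

A \emph{minimal heteroclinic connection} is a nondecreasing $g:\R\to[-1,1]$ with $g(\pm\infty)=\pm1$ which has the least one-dimensional energy $\E_\R$ among all functions with these limits.

\subsection{Classification of minimizers}

Our main result is the following.

\begin{theorem}[One-dimensional symmetry]\label{MAIN}
Let $u$ be a local minimizer of \eqref{ENERGY}. Suppose that $n\le7$, or that $n=8$ and $u$ is monotone in one direction. Then either $u\equiv1$, or $u\equiv-1$, or
\begin{equation}\label{1D}
u(x)=g(x\cdot\nu)
\end{equation}
for a unit vector $\nu$ and a minimal heteroclinic connection $g$. Conversely, all these functions are local minimizers.
\end{theorem}

The dimension enters only through the flatness of minimal boundaries. For $\rho>0$, let $\theta(\rho)$ be the least $\theta\ge1$ for which there is a unit vector $\nu$ with
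\begin{equation}\label{THETA}
(x\cdot\nu)\,u(x)>0\qquad\text{in }B_\rho\cap\{|x\cdot\nu|>\theta\}.
\end{equation}
We say that $u$ is \emph{asymptotically flat} if $\theta(\rho)/\rho\to0$ as $\rho\to\infty$.

\begin{theorem}[Rigidity in every dimension]\label{FLAT}
Every asymptotically flat local minimizer of \eqref{ENERGY} has the form \eqref{1D}. In particular, this holds if $u(x)\to\pm1$ as $x_n\to\pm\infty$, uniformly in the other variables.
\end{theorem}

The case $p=1$ has a geometric by-product. Let $\Per_r(E,\Omega):=\frac1{2r}\int_\Omega\osc_{B_r(x)}\chi_E\,dx$ be the perimeter of Minkowski type. Its minimizers under bounded perturbations are called Class~A minimizers in \cite{CDNV2}, where they are classified for $n=1$ and the Bernstein problem is raised.

\begin{corollary}\label{BERN}
If $n\le7$, a Class~A minimizer of $\Per_r$ is $\varnothing$, $\R^n$ or a half-space.
\end{corollary}

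\subsection{Optimality of the dimension}

Under assumption \eqref{W}, the bound $n\le7$ cannot be improved.

\begin{theorem}[Nonflat minimizers]\label{EIGHT}
Let $n\ge8$ and assume that
\begin{equation}\label{STEEP}
(1+s)^p+(1-s)^p+\frac{p\,r^p}2\,W(s)\ge2^p\qquad\text{for all }s\in[-1,1].
\end{equation}
Then \eqref{ENERGY} has a local minimizer which is not a function of one variable.
\end{theorem}

For $p=2$ and $W=1-s^2$, condition \eqref{STEEP} reads $r\ge\sqrt2$. It is not satisfied by the Allen-Cahn potential with $p=2$, for which we leave the existence of nonflat minimizers in $\R^8$ open.

\subsection{Strategy of the proof}

The core of the paper is Proposition~\ref{MV}. It says that a flat interface satisfies an approximate \emph{mean value property}: each level of $u$ is crossed at a height which is close to its own average over a large disc. Used once, this property traps the interface in a slab. Used again, it shows that every level set is flat.

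From Savin \cite{S1,S2} we take the idea of sliding curved barriers, measuring the set of contact points, and comparing with the energy along vertical lines. What has to be replaced is the barrier, together with all the elliptic regularity used near contact points. Our barrier is a step function whose values minimize a \emph{tilted} discrete energy (Lemma~\ref{BARRIER}). The tilt forces any contact with $u$ to have an amplitude which does not degenerate with the curvature. A contact of definite amplitude can then be detected by the energy alone.

\subsection*{Plan of the paper}
Section~\ref{S2} contains the basic estimates, and Section~\ref{S3} deals with the discrete one-dimensional problem. In Section~\ref{S4} we identify the blow-down limits. The barriers are built in Section~\ref{S5}, and the mean value property is proved in Section~\ref{S6}. Theorems~\ref{MAIN} and~\ref{FLAT} and Corollary~\ref{BERN} are proved in Section~\ref{S7}, and Theorem~\ref{EIGHT} in Section~\ref{S8}.

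\subsection*{Notation}
Suprema and infima of functions are essential ones, and pointwise statements on $u$ refer to its Lebesgue points. We write $x=(x',x_n)$, and $B'_\rho$ for balls in $\R^{n-1}$. The symbols $\vee$ and $\wedge$ denote maximum and minimum. Constants $c,C>0$ may change from line to line.

Dilating by $2r$ and replacing $W$ by $p\,r^pW$, we assume from now on that
\[
\E_\Omega(u)=\int_\Omega e(u)\,dx,\qquad e(u)(x):=\Big(\osc_{B(x)}u\Big)^p+W(u(x)),\qquad B(x):=B_{1/2}(x).
\]
Since \eqref{W} is preserved when $W(s)$ is replaced by $W(-s)$, each statement about one phase has a counterpart for the other.

\section{Energy, decay and density estimates}\label{S2}

We start with the submodularity inequality
\begin{equation}\label{SUB}
e(u\vee v)+e(u\wedge v)\le e(u)+e(v).
\end{equation}
Indeed, if $M_1,M_2$ and $m_1,m_2$ are the suprema and infima of $u,v$ on a ball, the oscillations of $u\vee v$ and $u\wedge v$ are at most $M_1\vee M_2-m_1\vee m_2$ and $M_1\wedge M_2-m_1\wedge m_2$. These numbers lie between $\osc u$ and $\osc v$ and have sum $\osc u+\osc v$, so \eqref{SUB} follows by convexity. Testing minimality with $u\wedge v$, we deduce:
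\begin{equation}\label{COMP}
\text{if $u$ is a local minimizer and $\{u>v\}$ is bounded, then }\int_{\R^n}\big(e(u\vee v)-e(v)\big)\,dx\le0.
\end{equation}

The value of $u$ at a Lebesgue point in the closure of a ball lies between its infimum and supremum on that ball. Hence, for a unit vector $\nu$,
\begin{equation}\label{SLICE}
e(u)(x)\ge|u(x+\nu/2)-u(x-\nu/2)|^p+W(u(x))
\end{equation}
whenever the three points are Lebesgue points. For the same reason, the oscillation on a ball of $\R^n$ is at least the oscillation on its central $m$-dimensional section, for almost every one of a family of parallel $m$-planes. Equality holds for functions which are constant in the orthogonal directions. Integrating, we see that
\begin{equation}\label{CYL}
\text{a local minimizer in $\R^m$, extended trivially to $\R^n$, is a local minimizer.}
\end{equation}

For a unit cube $Q$, let $Q^*$ and $Q^{**}$ be the concentric cubes of sides $3$ and $5$. Since $B_{1/4}(x)\subset B(y)$ for $y\in B_{1/4}(x)$, a covering argument and \eqref{W} give
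\begin{equation}\label{LOC}
\Big(\osc_{Q^*}u\Big)^p+\sup_{Q^*}(1-u^2)^p\le C\,\E_{Q^{**}}(u).
\end{equation}
In particular there is $\eps_0>0$ such that
\begin{equation}\label{PURE}
\text{if $\E_{Q^{**}}(u)\le\eps_0$, then $u>1/2$ in $Q^*$ or $u<-1/2$ in $Q^*$.}
\end{equation}
The next lemma is a discrete form of the argument of Caffarelli and C\'ordoba \cite{CC}.

\begin{lemma}\label{BASIC}
Let $u$ be a local minimizer and $x\in\R^n$.
\begin{itemize}
\item[(i)] $\E_{B_R(x)}(u)\le CR^{n-1}$ for $R\ge1$.
\item[(ii)] If $u\le b<1$ in $B_\rho(x)$, then $1+u(x)\le Ce^{-c\rho}$, with $c,C$ depending also on $b$.
\item[(iii)] If $u(x)>-1/2$, then $|\{u>1/2\}\cap B_R(x)|\ge cR^n$ for $R\ge C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K_m:=x+(-m,m)^n$ and $E_m:=\E_{K_m}(u)$. Divide $K_m$ into unit cubes, and let $N_m$ be the number of those on which $\sup u>b$. We compare $u$ with the function equal to $-1$ in $K_m$ and to $u$ elsewhere. Its energy density vanishes in $K_{m-1}$, and is bounded by $\sup_{Q^*}(1+u)^p+e(u)$ on each cube $Q\subset K_{m+1}\setminus K_{m-1}$. As the density is also bounded by a constant, (i) follows. If $\sup_Qu\le b$, then $\sup_{Q^*}(1+u)^p\le C\E_{Q^{**}}(u)$ by \eqref{LOC}. Thus, for $m\ge3$,
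\begin{equation}\label{HOLE}
E_{m+1}\le C(E_{m+3}-E_{m-3})+C(N_{m+1}-N_{m-1}).
\end{equation}

In case (ii) we have $N_m=0$ for $m\le\rho/\sqrt n$, and \eqref{HOLE} gives $E_{m-3}\le\frac{C}{C+1}E_{m+3}$ in this range. By iteration and (i), $E_3\le Ce^{-c\rho}$. We conclude by \eqref{LOC}.

In case (iii) we take $b=-1/2$, so that $N_1\ge1$. By \eqref{PURE}, a counted cube adjacent to an uncounted one has $\E_{Q^{**}}(u)>\eps_0$. The isoperimetric inequality for the union of the counted cubes gives
\[
N_m^{\frac{n-1}n}\le C(N_m-N_{m-1}+E_{m+2}).
\]
With \eqref{HOLE}, the quantity $F_m:=E_m+N_m\geq1$ satisfies
\[
F_m^{\frac{n-1}n}\le2N_m^{\frac{n-1}n}+E_m\le C(F_{m+4}-F_{m-2}).
\]
Hence $F_m\ge cm^n$, and $N_m\ge cm^n$ for large $m$ by (i). By (i) and \eqref{PURE}, $u>1/2$ on all but $Cm^{n-1}$ of the counted cubes.
\end{proof}

\section{Discrete heteroclinic connections}\label{S3}

As in \cite{CDNV}, the one-dimensional problem is governed by sequences. For $w\in[-1,1]^\Z$ and $k\in\Z$ we set
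\[
e_k(w):=W(w_k),\qquad e_{k+\frac12}(w):=|w_{k+1}-w_k|^p,\qquad\G(w):=\sum_{t\in\frac12\Z}e_t(w).
\]
We call $w$ a \emph{transition} if $w_k\to\pm1$ as $k\to\pm\infty$. Let $c_0$ be the infimum of $\G$ over transitions, and $\D:=\G-c_0$. The functional $\G$ is submodular as in \eqref{SUB}, so for transitions
\begin{equation}\label{SUBD}
\D(w\vee w')\le\D(w)+\D(w').
\end{equation}
The two lemmas below are in the spirit of Aubry-Mather theory, see \cite{Ba}. Their constants depend also on $s$.

\begin{lemma}\label{TAIL}
We have $c_0>0$. Let $s\in(-1,1)$ and let $w$ be a transition with $w_0\le s$ and $\D(w)\le c$. Then
\[
1+w_k\le C\big(e^{-c|k|}+\D(w)^{1/p}\big)\qquad\text{for all }k\le0.
\]
\end{lemma}

\begin{proof}
At the first $k\geq1$ with $w_k>s$, either $w_k\le\frac{1+s}2$ or $w_k-w_{k-1}\ge\frac{1-s}2$. Hence $\sum_{t\ge0}e_t(w)\ge2c_1$ for some $c_1>0$, which also shows that $c_0>0$.

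Suppose that $\D(w)\le c_1$. For $k<0$ let $S_k:=\sum_{t\le k}e_t(w)\le c_0-c_1$. Replacing the terms after $w_k$ by $1$, we get $c_0\le S_k+(1-w_k)^p$. So $(1-w_k)^p\ge c_1$, and $(1+w_k)^p\le CW(w_k)$ by \eqref{W}. Replacing instead the terms before $w_k$ by $-1$, we get
\[
S_k\le(1+w_k)^p+W(w_k)+\D(w)\le C(S_k-S_{k-1})+\D(w).
\]
Thus $S_{k-1}-\D(w)\le(1-1/C)(S_k-\D(w))$, and $S_k\le Ce^{-c|k|}+\D(w)$. We conclude since $(1+w_k)^p\le CS_k$.
\end{proof}

\begin{lemma}\label{TOP}
Let $s\in(-1,1)$. Among the transitions with $\D(w)=0$ and $w_0\le s$ there is a largest one, $U=U^s$. It is nondecreasing, it converges exponentially to $\pm1$, and $U_1>s$.

Moreover, for every $\beta>0$ there is $\eps>0$ such that each transition with $\D(w)\le\eps$ and $w_0\le s$ satisfies $w_k\le U_k+\beta$ for all $k$.
\end{lemma}

\begin{proof}
Take a minimizing sequence of transitions, shifted so that $w_0\le s<w_1$. By Lemma~\ref{TAIL} for both phases and Fatou's lemma, a pointwise limit is a transition with $\D=0$. So the class in the statement is not empty. It is closed under maxima by \eqref{SUBD}, and under increasing limits by Lemma~\ref{TAIL}. Hence it has a largest element $U$. If $U_1\le s$, maximality gives $U_{k+1}\le U_k$ for all $k$, which is impossible. The exponential convergence follows from Lemma~\ref{TAIL}.

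Suppose that $U_k>U_{k+1}$. If $U_k=1$, replace all later terms by $1$. Otherwise, delete the terms strictly between $U_k$ and the first later term which is at least $U_k$. In both cases $\G$ decreases, a contradiction.

Finally, suppose that the last claim fails for transitions $w^j$ with $\D(w^j)\to0$. By \eqref{SUBD} we may assume $w^j\ge U$. By Lemma~\ref{TAIL}, the indices at which $w^j>U+\beta$ stay bounded. A pointwise limit of $w^j$ is then a transition with $\D=0$ and $w_0\le s$ which exceeds $U$ somewhere, a contradiction.
\end{proof}

We identify a nondecreasing sequence $V$ with the right continuous step function $V(t):=V_{\lfloor t\rfloor}$. If $d:\R^n\to\R$ is $1$-Lipschitz, then
\begin{equation}\label{LIP}
e(V(d))\le e_V(d),\qquad\text{where }e_V(t):=\big(V(t+\tfrac12)-V(t-\tfrac12)\big)^p+W(V(t)),
\end{equation}
and $\int_\R e_V=\G(V)$. Together with \eqref{SLICE}, this shows that $c_0$ is the energy of the minimal heteroclinic connections.

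\section{Blow-down limits}\label{S4}

We use the following classical fact, see \cite[Chapter 17]{Gi}, and \cite[Proposition 3.1]{CL} for this formulation of the second case:
\begin{equation}\label{SIMONS}
\parbox{0.85\textwidth}{a local minimizer $E$ of the perimeter in $\R^n$ is $\varnothing$, $\R^n$ or a half-space, provided that $n\le7$, or $n=8$ and $\chi_E$ is monotone in one direction.}
\end{equation}
The passage to the perimeter follows the scheme of \cite{Mo}.

\begin{proposition}\label{BLOW}
Under the assumptions of Theorem~\ref{MAIN}, either $u\equiv\pm1$ or $u$ is asymptotically flat.
\end{proposition}

\begin{proof}
Let $P$ be the union of the unit cubes of the integer grid on which $\sup u>-1/2$. By \eqref{LOC}, \eqref{PURE} and Lemma~\ref{BASIC}(i),
\[
\Per(P,B_R)+\int_{B_R}|u-(2\chi_P-1)|^p\,dx\le CR^{n-1}.
\]
So any sequence $R_j\to\infty$ has a subsequence along which $u(R_j\,\cdot)\to2\chi_E-1$ in $L^1_{\rm loc}$, for a set $E$ of locally finite perimeter, and the measures $A\mapsto R_j^{1-n}\E_{R_jA}(u)$ converge weakly to a measure $\mu$.

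\medskip\noindent{\bf Step 1: $\mu\ge c_0|D\chi_E|$.}
Let $x_0$ be in the reduced boundary of $E$, with normal $\nu$. We decompose $R_jB_\sigma(x_0)$ into progressions $\{x+k\nu\}_k$, where $x$ ranges over a cylinder of height one over the equatorial disc. Fix $\eps>0$. A progression containing a point with $u<-1+\eps$ and a point with $u>1-\eps$ has discrete energy at least $c_0-2\eps^p$ between them. Since $E$ blows up to a half-space at $x_0$, the proportion of the other progressions tends to zero as $j\to\infty$ and then $\sigma\to0$. By \eqref{SLICE},
\[
\liminf_{\sigma\to0}\mu\big(\overline{B_\sigma(x_0)}\big)/|B'_\sigma|\ge c_0,
\]
and the claim follows by differentiation of measures.

\medskip\noindent{\bf Step 2: $E$ minimizes the perimeter.}
Let $F$ be a smooth bounded open set with signed distance $d_F$, positive inside. Put $v_j(x):=U(R_jd_F(x/R_j))$, with $U=U^0$. By \eqref{LIP} and the coarea formula,
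\[
\limsup_{j\to\infty}R_j^{1-n}\E_{B_{bR_j}}(v_j)\le c_0\Per(F,\overline{B_b})\qquad\text{for every }b>0.
\]
Let $a<b$ and compare $u$ with the function equal to $v_j$ in $B_\rho$ and to $u$ outside. Within distance $1/2$ from $\partial B_\rho$, its energy density is at most $C\big(e(u)+e(v_j)+\int_{B(x)}|u-v_j|\big)$. Averaging over $\rho\in(aR_j,bR_j)$ and using Step 1, we obtain
\[
c_0\Per(E,B_a)\le c_0\Per(F,\overline{B_b})+\frac C{b-a}\,\big|(E\triangle F)\cap(B_b\setminus B_a)\big|.
\]
If $F_0\triangle E\Subset B_a$, we approximate $F_0\cap B_{b+1}$ by smooth sets $F$ in volume and perimeter, and then let $b\searrow a$. This gives $\Per(E,B_a)\le\Per(F_0,B_a)$ for a.e.\ such $a$, as claimed.

\medskip\noindent{\bf Step 3: conclusion.}
If $u\not\equiv\pm1$, then $u$ takes both signs, by Lemma~\ref{BASIC}(ii). By Lemma~\ref{BASIC}(iii), both $E$ and its complement have positive measure in every ball centered at $0$. Hence $E=\{x\cdot\nu>0\}$ for some $\nu$, by \eqref{SIMONS}. Fix $\eps>0$. If, for infinitely many $j$, there were points $x_j\in B_{R_j}$ with $|x_j\cdot\nu|>\eps R_j$ and $(x_j\cdot\nu)u(x_j)\le0$, then Lemma~\ref{BASIC}(iii) would contradict the convergence in $L^1_{\rm loc}$. So $\theta(R_j)/R_j\to0$ along the subsequence. Since $R_j$ was arbitrary, $u$ is asymptotically flat.
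\end{proof}

\section{Construction of the barriers}\label{S5}

In this section and in the next one we fix $s\in(-1,1)$ and $U=U^s$. Constants depend only on $n$, $p$, $W$ and $s$. The parameter $\kappa$ plays the role of a curvature, and $J$ that of the area element of parallel surfaces.

\begin{lemma}\label{BARRIER}
Let $\eta>0$ be small and $0<\kappa\le\kappa_0(\eta)$. Set $\beta:=\eta^5$ and $L:=\lceil\log^2\kappa\rceil$. There are an integer $N\le C\log(1/\eta)$ and a nondecreasing sequence $V$, with
\[
V_k=-1+\kappa^2\ \text{ for }k\le-L,\qquad V_0\le s+\eta,\qquad V_k=1\ \text{ for }k\ge L,
\]
having the following property. Let $J\in C^1([-L,L])$ be positive, with $|J'|\le2n^2\kappa J$. Let $w\ne V$ be a sequence with $w_{-L}=V_{-L}$ and $V_k\le w_k\le V_{k+1}$ for all $k$, such that
\begin{equation}\label{LOWER}
\sum_{t\in\frac12\Z,\ |t|\le L}J(t)\big(e_t(w)-e_t(V)\big)\le0.
\end{equation}
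Then
\begin{itemize}
\item[(i)] $J'>-\eta\kappa J$ at some point;
\item[(ii)] $w_k>V_k\vee(U_k+\beta)$ for some $k$ with $|k|\le N$.
\end{itemize}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1: definition of $V$.}
Let $\gamma:=(U_1-s)/2\in(0,1)$ and $\alpha:=\eta\gamma^{p-1}/16$. Let $\Lambda=\Lambda(n,p)>1$ be fixed as in Step 4. We call $(v_k)_{|k|\le L}$ admissible if it is nondecreasing and
\[
v_{-L}=-1+\kappa^2,\qquad v_L=1,\qquad v_{-1}\le s+\eta,\qquad v_k\ge U_k.
\]
Let $\hat v$ be the transition obtained by extending $v$ by $\pm1$. We take $V$ to be a minimizer, in this compact class, of
\[
\mathcal F(v):=\D(\hat v)+\alpha\kappa\,(v_0-U_0)-\Lambda\kappa\sum_{|k|\le L}(v_k-U_k)\wedge\beta,
\]
and we extend $V$ by its two end values.

For small $\kappa$, the sequence equal to $U_k\vee(-1+\kappa^2)$ for $k<L$ and to $1$ for $k=L$ is admissible, because $U$ converges exponentially. By \eqref{W}, its value of $\mathcal F$ is at most $CL\kappa^2$. Therefore
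\begin{equation}\label{TILT}
\D(\hat V)+\alpha\kappa(V_0-U_0)\le CL\kappa^2+\Lambda\kappa\sum_{|k|\le L}(V_k-U_k)\wedge\beta.
\end{equation}
In particular $\D(\hat V)\le C\kappa L$. Since $V_{-1}\le\frac{1+s}2$ and $V\ge U$, Lemmas~\ref{TAIL} and~\ref{TOP} give
\[
V_{k+1}-U_k\le Ce^{-c|k|}+C(\kappa L)^{1/p}\qquad\text{for all }k.
\]
For small $\kappa$, the sum in \eqref{TILT} is then at most $C\sqrt\beta$. It follows that $V_0-U_0\le C\eta^{3/2}\le\eta$. Thus, for small $\eta$ and a suitable $N\le C\log(1/\eta)$,
\begin{equation}\label{VPROP}
V_0\le s+\eta,\qquad V_1-V_0\ge\gamma,\qquad V_{k+1}\le U_k+\beta\ \text{ for }|k|>N.
\end{equation}

\medskip\noindent{\bf Step 2: partial sums.}
Let $w$ and $J$ be as in the statement. We normalize $J(0)=1$, so that $\frac12\le J\le2$. Put
\[
\xi_k:=w_k-V_k\ge0,\qquad S_t:=\sum_{t'\le t}\big(e_{t'}(w)-e_{t'}(V)\big),\qquad S:=S_L.
\]
Summing by parts, the left hand side of \eqref{LOWER} equals
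\begin{equation}\label{ABEL}
J(L)S+\sum_{-L\le t<L}\big(J(t)-J(t+\tfrac12)\big)S_t.
\end{equation}
Every sequence $v$ with $v_k\in\{V_k,w_k\}$ is admissible: it is nondecreasing, and $v_{-1}\le V_0\le s+\eta$. By the minimality of $V$, the quantity $m(v):=\sum_t(e_t(v)-e_t(V))$ satisfies
\begin{equation}\label{MINV}
m(v)\ge-\alpha\kappa(v_0-V_0)+\Lambda\kappa\sum_k\big[(v_k-U_k)\wedge\beta-(V_k-U_k)\wedge\beta\big].
\end{equation}
For $j\in\Z$ let $w^j$ be equal to $w$ for $k\le j$ and to $V$ for $k>j$. Then
\[
m(w^j)=S_j+(V_{j+1}-w_j)^p-(V_{j+1}-V_j)^p=S_{j+\frac12}+(V_{j+1}-w_j)^p-(w_{j+1}-w_j)^p,
\]
and consequently
\begin{equation}\label{CUT}
S_j\ge m(w^j)+(V_{j+1}-V_j)^{p-1}\xi_j,\qquad S_{j+\frac12}\ge m(w^j).
\end{equation}

\medskip\noindent{\bf Step 3: proof of (i).}
If (i) fails, then $J(t)-J(t+\frac12)\ge\eta\kappa/4$. By \eqref{MINV}, $m(w^j)\ge-\alpha\kappa\xi_0$ for all $j$. Hence \eqref{ABEL} is at least
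\[
-J(-L)\,\alpha\kappa\xi_0+\frac{\eta\kappa}4\sum_j(V_{j+1}-V_j)^{p-1}\xi_j\ \ge\ \frac{\eta\kappa}8\sum_j(V_{j+1}-V_j)^{p-1}\xi_j,
\]
where we used \eqref{VPROP} and the choice of $\alpha$. The last sum is positive, because $w\neq V$ and $\xi_j\le V_{j+1}-V_j$. This contradicts \eqref{LOWER}.

\medskip\noindent{\bf Step 4: proof of (ii).}
If (ii) fails, then by \eqref{VPROP}, for every $k$, either $\xi_k=0$ or $w_k\le U_k+\beta$. So \eqref{MINV} becomes
\[
m(v)\ge(\Lambda-1)\kappa\sum_k(v_k-V_k)\ge0.
\]
In particular $S\ge(\Lambda-1)\kappa\sum_k\xi_k$, and $S_t\ge0$ by \eqref{CUT}. Now take $v$ equal to $V$ for $k\le j$ and to $w$ for $k>j$. For $t\in\{j,j+\frac12\}$, the numbers $m(v)$ and $S-S_t$ differ by at most $C_p(\xi_j+\xi_{j+1})$. Hence
\[
0\le S_t\le S+C_p(\xi_j+\xi_{j+1}).
\]
Since $|J(t)-J(t+\frac12)|\le2n^2\kappa$ and $\kappa L$ is small, \eqref{ABEL} is at least
\[
\frac S2-2n^2\kappa\Big(4LS+4C_p\sum_k\xi_k\Big)\ge\frac S4-8n^2C_p\,\kappa\sum_k\xi_k.
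\]
This is positive if $\Lambda:=2+32n^2C_p$, again contradicting \eqref{LOWER}.
\end{proof}

\section{A mean value property for flat interfaces}\label{S6}

Fix a radial $\varphi\in C_c^\infty(B'_1)$ with $\varphi\ge0$ and $\int\varphi=1$, and let $\varphi_l:=l^{1-n}\varphi(\cdot/l)$. We measure the height at which $u$ crosses the level $s$, and its average, by
\begin{equation}\label{PSI}
\psi(x'):=\frac12\int_{-l}^l\sgn\big(s-u(x',t)\big)\,dt,\qquad\bar\psi:=\int\varphi_l\,\psi\,dx'.
\end{equation}

\begin{proposition}\label{MV}
For every $s\in(-1,1)$ and $\delta>0$ there is $\eps>0$ with the following property. Let $1\le\theta\le\eps l$, and let $u$ be a local minimizer such that
\begin{equation}\label{F}
x_n\,u(x)>0\qquad\text{whenever }|x|<\frac{l^2}\theta\ \text{ and }\ |x_n|>\theta\Big(1+\frac{|x'|^2}{l^2}\Big).
\end{equation}
Then
\[
u\le s+\delta\ \text{ in }B_l\big((\bar\psi-\delta\theta-l)e_n\big)\qquad\text{and}\qquad u\ge s-\delta\ \text{ in }B_l\big((\bar\psi+\delta\theta+l)e_n\big).
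\]
\end{proposition}

\begin{proof}
The second inequality is the first one for $-u(x',-x_n)$ and the level $-s$. To prove the first, we fix a small $\eta>0$ and set
\[
R:=\sqrt\eta\,\frac{l^2}\theta,\qquad\kappa:=\frac1R.
\]
We write $o(1)$ for quantities which tend to zero as $\theta/l\to0$, with $\eta$ fixed. The constants $C$ do not depend on $\eta$. We take $V,\beta,N,L$ from Lemma~\ref{BARRIER}, and note that $l/R=o(1)$ and $L\le C\log^2l$. By \eqref{F} and Lemma~\ref{BASIC}(ii),
\begin{equation}\label{PSIB}
u(x',t)>s\ \text{ for }C\theta<t<l,\qquad|\psi(x')|\le C\theta\qquad(x'\in B'_{3l}).
\end{equation}

\medskip\noindent{\bf Step 1: sliding spherical barriers.}
For $y\in B'_{3l}$ let $z(y):=(y,-R)$. For small $\eta$, \eqref{F} gives $u<0$ in $B_{R-C\theta}(z(y))$ and in $B_{2R}(z(y))\cap\{x_n<-R/2\}$. By Lemma~\ref{BASIC}(ii),
\begin{equation}\label{DEEP}
u\le-1+\kappa^2\quad\text{in }B_{R-C\theta-L}(z(y))\ \text{ and in }B_{3R/2}(z(y))\cap\{x_n\le-3R/4\}.
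\end{equation}
Let $\rho(y)$ be the largest number such that
\begin{equation}\label{TRAP}
u(x)\le V\big(|x-z(y)|-\rho(y)\big)\qquad\text{for all }x.
\end{equation}
Explicitly, if $K_k$ is the set of Lebesgue points at which $u>V_k$, then
\[
\rho(y)=\min_{-L\le k<L}\big(\dist(z(y),K_k)-k-1\big).
\]
By \eqref{TRAP} and Lemma~\ref{BASIC}(ii),
\begin{equation}\label{INSIDE}
u\le s+\eta\ \text{ in }B_{\rho(y)+1}(z(y)),\qquad u\le-1+\kappa^2\ \text{ in }B_{\rho(y)-L/2}(z(y)).
\end{equation}
Set $h:=\rho-R$. From \eqref{DEEP} we get $h\ge-C\theta-2L$. From \eqref{INSIDE}, \eqref{F} and Lemma~\ref{BASIC}(ii) we get $h\le C\theta$. All the distances in the formula for $\rho$ are therefore at least $R/2$, so $\rho$ is semiconcave, with $D^2\rho\le\frac2RI$. At points of differentiability, whenever $B'_\lambda(y)\subset B'_{3l}$,
\begin{equation}\label{GRAD}
|\nabla\rho(y)|\le\frac1\lambda\osc_{B'_\lambda(y)}h+\frac\lambda R.
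\end{equation}
Taking $\lambda=l$, we see that $|\nabla\rho|=o(1)$ in $B'_{2l}$. Finally, the function
\[
G(y):=\frac{|y|^2-\rho(y)^2}2
\]
is semiconvex. By Alexandrov's theorem, it has a second order Taylor expansion almost everywhere.

\medskip\noindent{\bf Step 2: the contact points.}
Let $y_0\in B'_{2l}$ be a point with such an expansion, and let $\nu_0$ be the unit vector with horizontal part $-\nabla\rho(y_0)$ and positive last component. We claim that
\begin{equation}\label{HESS}
D^2G(y_0)\ge\frac1{2n}I,\qquad\tr\big(D^2G(y_0)^{-1}\big)\le n-1+2\eta,
\end{equation}
and that, for some $k$ with $|k|\le N$,
\begin{equation}\label{CONTACT}
x^*:=z(y_0)+(\rho(y_0)+k+1)\nu_0\ \text{ is a limit of points at which }u>U_k+\beta.
\end{equation}

Let $A$ be a symmetric matrix with $A>D^2G(y_0)$ and $A\ge\frac1{2n}I$. Let $\tilde G$ be the quadratic polynomial with Hessian $A$ which agrees with $G$ to first order at $y_0$, and let $\tilde\rho:=(|y|^2-2\tilde G)^{1/2}$. On a small closed ball $Y$ centered at $y_0$ we have $\tilde\rho<\rho$, except at $y_0$, where equality holds. We define the $1$-Lipschitz function
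\begin{equation}\label{DEFD}
d(x):=\min_{y\in Y}\big(|x-z(y)|-\tilde\rho(y)\big).
\end{equation}
For $y\in Y$ and $|t|\le2L$ we also set
\[
\nu(y):=\Big(-\nabla\tilde\rho,\sqrt{1-|\nabla\tilde\rho|^2}\Big),\qquad X(y,t):=z(y)+(\tilde\rho(y)+t)\,\nu(y),
\]
\[
\Pi:=I-\nabla\tilde\rho\otimes\nabla\tilde\rho,\qquad M(y,t):=\Pi-(\tilde\rho+t)D^2\tilde\rho=A+\frac t{\tilde\rho}(A-\Pi).
\]
The matrix $M$ is positive definite, since $L/R=o(1)$. The function minimized in \eqref{DEFD}, for $x=X(y,t)$, has a critical point at $y$, with Hessian $M/(\tilde\rho+t)$ there. If $Y$ is small, this function is therefore strictly convex on $Y$, and $y$ is its only minimum point. Hence $d(X(y,t))=t$ and $X$ is injective. Conversely, if $x_n>-R$ and the minimum in \eqref{DEFD} is attained at an interior point $y$, then $x=z(y)+(\tilde\rho(y)+d(x))\nu(y)$.

The Jacobian of $X$ is $J(y,t)=\det M(y,t)/\nu_n(y)$. With $A_1:=I-A^{-1}\Pi$, which has norm at most $1+2n$, we find
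\begin{equation}\label{JAC}
\partial_t\log J=\frac1{\tilde\rho}\tr\Big[\Big(I+\frac t{\tilde\rho}A_1\Big)^{-1}A_1\Big]=\kappa\big(n-1-\tr A^{-1}+o(1)\big),
\end{equation}
uniformly in $y_0$ and $A$. In particular $|\partial_tJ|\le2n^2\kappa J$.

We now push the barrier slightly. Choose $\tau\in(0,1)$ with $\rho\ge\tilde\rho+\tau$ on $\partial Y$, and put
\[
v:=V(d-\tau),\qquad w:=u\vee v.
\]
By \eqref{TRAP} we have $u\le V(d)$ everywhere, and $u(x)\le v(x)$ if the minimum in \eqref{DEFD} is attained on $\partial Y$. On the other hand, $v\le V(|x-z(y_0)|-\rho(y_0)-\tau)$, so $\{u>v\}$ has positive measure by the maximality of $\rho(y_0)$. On this set we have $d-\tau<L$, and also $d\ge-L/2$ and $x_n>-3R/4$, by \eqref{INSIDE} and \eqref{DEEP}. So it is contained in the tube
\[
\mathcal T:=\{X(y,\tau+t):\ y\in\operatorname{int}Y,\ |t|<L+1\}.
\]

We claim that $e(w)\ge e(v)$ a.e.\ outside $\mathcal T$. Only the oscillation term matters, and only when $B(x)$ meets $\{u>v\}$. For such $x\notin\mathcal T$, the minimum in \eqref{DEFD} is attained at some $y\in\partial Y$. Both $u$ and $v$ are then bounded by $V(|\cdot-z(y)|-\tilde\rho(y)-\tau)$. Looking at the points of $B(x)$ closest to $z(y)$, and using the right continuity of $V$, we get
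\[
\inf_{B(x)}w\le V\big(d(x)-\tau-\tfrac12\big)\le\inf_{B(x)}v.
\]
Since $w\ge v$, the claim follows.

Inside $\mathcal T$ we apply \eqref{SLICE} to $w$ in the direction $\nu(y)$, and \eqref{LIP} to $v$. For $t\in(0,1)$ let $w^{y,t}_k:=w(X(y,\tau+t+k))$ if $|k|\le L$, and $w^{y,t}_k:=V_k$ otherwise. Then \eqref{COMP} gives
\[
\int_Y\int_0^1\ \sum_{j\in\frac12\Z,\ |j|\le L}J(y,\tau+t+j)\big(e_j(w^{y,t})-e_j(V)\big)\,dt\,dy\le0.
\]
For a.e.\ $(y,t)$ all the points involved are Lebesgue points, $V_k\le w_k^{y,t}\le V_{k+1}$, and $w^{y,t}_{-L}=V_{-L}$. Also, $w^{y,t}\ne V$ on a set of positive measure. Hence there is such a pair $(y,t)$ with $w^{y,t}\ne V$ for which the sum is nonpositive, and Lemma~\ref{BARRIER} applies.

By part (i) of that lemma and \eqref{JAC}, $\tr A^{-1}\le n-1+2\eta$. If $\lambda_i$ are the eigenvalues of $D^2G(y_0)$, we let $A$ decrease to the matrix with the same eigenvectors and eigenvalues $\lambda_i\vee\frac1{2n}$. We obtain
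\[
\sum_i\Big(\lambda_i\vee\frac1{2n}\Big)^{-1}\le n-1+2\eta<2n,
\]
which proves \eqref{HESS}.

By part (ii), $u>V_k\vee(U_k+\beta)$ at $X(y,\tau+t+k)$ for some $|k|\le N$. Since $u\le V(d)$, this forces $1\le\tau+t<1+\tau$. Letting $Y$ shrink to $y_0$ and $\tau\to0$, we obtain \eqref{CONTACT}.

\medskip\noindent{\bf Step 3: consequences for $h$ and for the contact map.}
By \eqref{HESS} and the inequalities between means, a.e.\ in $B'_{2l}$ we have $\Delta G\ge n-1-2\eta$ and $\det D^2G\ge e^{-2\eta}$. The singular part of $D^2G$ is nonnegative. So $G$ is uniformly convex, and $\Delta\rho^2\le4\eta$ in the sense of distributions. The mean value inequality gives $\int\varphi_l\,\rho^2\le\rho(0)^2+2\eta l^2$, and therefore
\begin{equation}\label{SUPER}
\int\varphi_l\,h\,dy\le h(0)+2\sqrt\eta\,\theta.
\end{equation}
The map $\Gamma:=\nabla G=y-\rho\nabla\rho$ is injective where it is defined. By the area formula for approximately differentiable injective maps \cite[Lemma 5.5.3]{AGS},
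\begin{equation}\label{AREA}
\int_{B'_l}f(\Gamma(y))\,dy\le e^{2\eta}\int_{\R^{n-1}}f\,dx'\qquad\text{for every Borel }f\ge0.
\end{equation}

By Lemma~\ref{BASIC}(ii), the point $x^*$ in \eqref{CONTACT} is outside $B_{R-C\theta-C\log(1/\beta)}(z(y_0))$. This improves the lower bound on $h$, and gives
\begin{equation}\label{HB}
|h|\le C\theta\log(1/\eta)\qquad\text{in }B'_{2l}.
\end{equation}
Using \eqref{GRAD} with $\lambda=\eta^{1/4}l$, we conclude that
\begin{equation}\label{MOVE}
|\Gamma(y)-y|=\rho|\nabla\rho|\le\sigma l\quad\text{a.e. in }B'_l,\qquad\text{where }\sigma:=C\eta^{1/4}\log(1/\eta).
\end{equation}
By \eqref{PSIB}, the function $f:=C\theta-\psi$ takes values in $[0,2C\theta]$ on $B'_{2l}$. Since $\varphi_l(y)\le\varphi_l(\Gamma(y))+C\sigma l^{1-n}$, \eqref{AREA} gives $\int\varphi_l\,f(\Gamma)\le\int\varphi_lf+C\sigma\theta$. That is,
\begin{equation}\label{PUSH}
\bar\psi\le\int\varphi_l(y)\,\psi(\Gamma(y))\,dy+C\sigma\theta.
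\end{equation}

\medskip\noindent{\bf Step 4: most vertical lines have almost minimal energy.}
Let $T:=\sqrt{\theta l}$. Let $u^T$ be equal to $u$ for $|x_n|<T$ and to $\sgn x_n$ elsewhere, and set
\[
\mathcal X(x'):=\int_\R e(u^T)(x',t)\,dt-c_0.
\]
By \eqref{SLICE}, $\mathcal X\ge0$ a.e. By \eqref{F} and Lemma~\ref{BASIC}(ii), $|u-\sgn x_n|\le Ce^{-c\sqrt l}$ when $|x'|\le2l+2$ and $||x_n|-T|\le2$. We compare $u$ with the function equal to $U(x_n)$ in $B'_{2l}\times(-T,T)$ and to $u$ elsewhere. This gives
\begin{equation}\label{EXCESS}
\int_{B'_{2l}}\mathcal X\,dx'\le Cl^{n-2}T+Cl^{n-1}e^{-c\sqrt l}=o(1)\,l^{n-1}.
\end{equation}
Take $\eps_1>0$ as in Lemma~\ref{TOP} for $\beta/2$, with $\eps_1\le(\beta/2)^p$. We call $y\in B'_l$ \emph{good} if it is a point as in Step 2, almost every point of the vertical line over $\Gamma(y)$ is a Lebesgue point, and $\mathcal X(\Gamma(y))\le\eta\eps_1$. By \eqref{AREA} and \eqref{EXCESS}, the points which are not good have measure $o(1)\,l^{n-1}$.

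\medskip\noindent{\bf Step 5: a contact point locates the level $s$.}
We claim that, for every good $y$,
\begin{equation}\label{LOCATE}
\psi(\Gamma(y))\le h(y)+1+\sigma\theta.
\end{equation}
Let $x':=\Gamma(y)$, let $x^*$ and $k$ be as in \eqref{CONTACT}, and put $a:=x^*_n-k$. The horizontal distance of $x^*$ from $x'$ is at most $(N+1)|\nabla\rho|=o(1)$. By \eqref{HB} and \eqref{MOVE},
\[
-C\theta\log^2(1/\eta)\le a\le h(y)+1.
\]
In particular $u=u^T$ near $x^*$.

For $t\in(a,a+1)$ consider the transition $w_i:=u^T(x',t+i)$. Let $o_i$ be the oscillation of $u^T$ on the ball $B((x',t+i-\frac12))$. Then
\[
\mathcal X(x')=\int_a^{a+1}\Big[\D(w)+\sum_i\big(o_i^p-|w_i-w_{i-1}|^p\big)\Big]dt,
\]
and all the terms in the bracket are nonnegative for a.e.\ $t$.

Suppose that $t\in(a+\eta,a+1-\eta)$ and $w_i\le s$ for some $i\ge0$. We show that the bracket is at least $\eps_1$. If $\D(w)\le\eps_1$, Lemma~\ref{TOP} gives $w_m\le U_{m-i}+\beta/2\le U_m+\beta/2$ for all $m$. The open ball $B((x',t+k-\frac12))$ contains $x^*$, so the supremum of $u^T$ on it is at least $U_k+\beta$. Hence
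\[
o_k\ge U_k+\beta-(w_{k-1}\wedge w_k)\ge|w_k-w_{k-1}|+\beta/2,
\]
and the bracket is at least $(\beta/2)^p\geq\eps_1$.

Since $y$ is good, it follows that $u^T(x',t+i)>s$ for all $i\ge0$ and for all $t\in(a,a+1)$ outside a set of measure $3\eta$. By \eqref{PSI} and \eqref{PSIB},
\[
\psi(x')\le a+\big|\{t\in(a,l):u(x',t)\le s\}\big|\le a+C\eta\,\theta\log^2(1/\eta).
\]
This proves \eqref{LOCATE} for small $\eta$.

\medskip\noindent{\bf Step 6: conclusion.}
We combine \eqref{PUSH}, \eqref{LOCATE} and \eqref{SUPER}, using \eqref{PSIB} and \eqref{HB} at the points which are not good. We obtain
\[
\bar\psi\le h(0)+1+\big(C\sigma+o(1)\big)\theta.
\]
Choose first $\eta\le\delta$ and then $\eps$ so small that the last term is at most $\delta\theta$. The ball $B_{\rho(0)+1}(z(0))$ has its top at height $h(0)+1$, so it contains $B_l((\bar\psi-\delta\theta-l)e_n)$. The conclusion follows from \eqref{INSIDE}.
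\end{proof}

\section{One-dimensional symmetry, and proofs of Theorems~\ref{MAIN} and~\ref{FLAT} and of Corollary~\ref{BERN}}\label{S7}

\begin{proof}[Proof of Theorem~\ref{FLAT}]
The function $\theta(\rho)$ is nondecreasing. We denote by $\nu(\rho)$ a corresponding direction in \eqref{THETA}.

\medskip\noindent{\bf Step 1: $\theta$ is bounded.}
Suppose not. We select extremal scales, as in the blow-up method of \cite{Si}. Since $\theta(\rho)/\rho\to0$, there are $l_j\to\infty$ such that, with $\theta_j:=\theta(l_j)$ and $\eps_j:=\theta_j/l_j$,
\[
\theta_j\to\infty,\qquad\eps_j\to0,\qquad\theta(\rho)\le2\eps_j\rho\quad\text{for all }\rho\ge l_j.
\]
For each $j$ we rotate coordinates so that $\nu(l_j)=e_n$. Comparing \eqref{THETA} at the scales $\rho$ and $2\rho$ gives $|\nu(2\rho)-\nu(\rho)|\le C\eps_j$ for $\rho\ge l_j$. Summing over dyadic scales, we find that $x_nu(x)>0$ whenever
\[
|x_n|>C\eps_j(l_j+|x|)\log(2+|x|/l_j).
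\]
Since $\eps_j\log(1/\eps_j)\to0$, it follows that for large $j$
\begin{equation}\label{GROW}
x_n\,u(x)>0\qquad\text{whenever }|x|<l_j^2/\theta_j\ \text{ and }\ |x_n|>C\theta_j(1+|x'|/l_j)^{3/2}.
\end{equation}

Let $\psi_j$ be given by \eqref{PSI} with $s=0$ and $l=l_j$, and set
\[
f_j(y):=\psi_j(l_jy)/\theta_j,\qquad H_j:=f_j*\varphi.
\]
By \eqref{GROW}, $|f_j(y)|\le C(1+|y|)^{3/2}$ on any fixed ball, for large $j$. So a subsequence of $H_j$ converges locally uniformly to a function $H$ with the same growth bound.

Fix $A\ge1$. By \eqref{GROW}, for $|y|\le A$ and large $j$, the translate $u(\cdot+(l_jy,0))$ satisfies \eqref{F} with $l=l_j$ and $\theta=C_A\theta_j$. Its value of $\bar\psi$ is $\theta_jH_j(y)$. We apply Proposition~\ref{MV} with an arbitrarily small $\delta$, and then Lemma~\ref{BASIC}(ii), recalling that $\theta_j\to\infty$. We find $\delta_j\to0$ such that, for $|x'|\le Al_j$ and $|x_n|\le l_j$,
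\begin{equation}\label{SIGN}
u(x)\text{ has the sign of }x_n-\theta_jH(x'/l_j)\text{ wherever }|x_n-\theta_jH(x'/l_j)|>\delta_j\theta_j.
\end{equation}
In particular $f_j\to H$ in $L^\infty_{\rm loc}$, and so $H=H*\varphi$. Since $\hat\varphi\ne1$ away from the origin, the Fourier transform of $H$ is supported at the origin. Thus $H$ is a polynomial, and it is affine by the growth bound.

The function $u$ takes both signs in a fixed ball, so \eqref{SIGN} forces $H(0)=0$. But then \eqref{SIGN} shows that \eqref{THETA} holds in $B_{l_j}$, in the direction of $(-\eps_j\nabla H,1)$, with $\theta=1\vee\delta_j\theta_j$. This is less than $\theta(l_j)$ for large $j$, a contradiction.

\medskip\noindent{\bf Step 2: every level set is flat.}
By Step 1, after a rotation, $x_nu(x)>0$ for $|x_n|>\theta$, with a fixed $\theta\ge1$. So \eqref{F} holds for every $l$. Fix $s\in(-1,1)$. By \eqref{PSIB}, the averages $\bar\psi$ converge to a number $a_s$ along a sequence $l\to\infty$. Letting $l\to\infty$ and then $\delta\to0$ in Proposition~\ref{MV}, we get
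\[
u\le s\ \text{ in }\{x_n<a_s\},\qquad u\ge s\ \text{ in }\{x_n>a_s\}.
\]
Since $s$ is arbitrary, $u(x)\le u(\tilde x)$ whenever $x_n<\tilde x_n$. Hence $u(x)=g(x_n)$ a.e., with $g$ nondecreasing. By Lemma~\ref{BASIC}(ii), $g(\pm\infty)=\pm1$. Letting $l\to\infty$ in \eqref{EXCESS} gives $\E_\R(g)\le c_0$, so $g$ is a minimal heteroclinic connection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
The classification follows from Proposition~\ref{BLOW} and Theorem~\ref{FLAT}. The converse follows from \eqref{CYL}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{BERN}]
Take $p=1$ and $W=1-s^2$. Let $E$ be a Class~A minimizer and $u:=2\chi_E-1$. If $v=u$ outside a ball, the sets $\{v>s\}$, for $s\in(-1,1)$, are competitors for $E$. Since $\osc v=\int_{-1}^1\osc\chi_{\{v>s\}}\,ds$ on every ball and $W(u)=0$, the function $u$ is a local minimizer. Now apply Theorem~\ref{MAIN}.
\end{proof}

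\section{Nonflat minimizers, and proof of Theorem~\ref{EIGHT}}\label{S8}

By \eqref{CYL} it is enough to consider $n=8$. In our normalization, \eqref{STEEP} reads
\begin{equation}\label{STEEP2}
(1+s)^p+(1-s)^p+\tfrac12W(s)\ge2^p.
\end{equation}
We trap a minimizer near the Simons cone, which is area minimizing by \cite{BDG}. The barriers are a variant of those of De Philippis and Paolini \cite{DP}, with a lower homogeneity that makes the curvature inequality strict to first order near the cone.

\medskip\noindent{\bf Step 1: the barriers.}
For $x=(y,z)\in\R^4\times\R^4$ let
\[
q:=\frac{|y|^2-|z|^2}{|x|^2},\qquad f:=|x|^{7/2}q,\qquad\nu:=\frac{\nabla f}{|\nabla f|}.
\]
A computation in polar coordinates for $(|y|,|z|)$ gives
\begin{equation}\label{DIV}
\operatorname{div}\nu=\frac{q\,\big(1+\frac{825}8q^2\big)}{|x|\,\big(4+\frac{33}4q^2\big)^{3/2}}.
\end{equation}
Let $k_1,\dots,k_7$ be the principal curvatures of the level set of $f$ through $x$, so that $\sum k_i=\operatorname{div}\nu$. Put $J(x,t):=\prod_i(1+tk_i)$. For large $|x|$,
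\[
\log\frac{J(x,1/2)}{J(x,-1/2)}=\operatorname{div}\nu+\sum_{j\ge1}\frac{\sum_ik_i^{2j+1}}{4^j(2j+1)}.
\]
The last series is a smooth function with gradient $O(|x|^{-4})$. It is invariant under $O(4)\times O(4)$ and odd under the exchange of $y$ and $z$, so it vanishes where $q=0$. Hence it is $O(|q|\,|x|^{-3})$. In view of \eqref{DIV}, there is $\lambda_0>0$ such that
\begin{equation}\label{STRICT}
J(x,1/2)<J(x,-1/2)\qquad\text{whenever }f(x)\le-\lambda_0.
\end{equation}
The hypersurfaces $\{f=-\lambda\}$ are dilations of $\{f=-1\}$, which has a tubular neighborhood of uniform width. Enlarging $\lambda_0$, we may assume that, for $\lambda\ge\lambda_0$, the map $(x,t)\mapsto x+t\nu(x)$ is a diffeomorphism of $\{f=-\lambda\}\times(-3,3)$ onto the $3$-neighborhood of $\{f=-\lambda\}$, with Jacobian $J\in[\frac34,\frac54]$. We set $v_\lambda:=\sgn(f+\lambda)$.

\medskip\noindent{\bf Step 2: the Dirichlet problem.}
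For an integer $j\geq1$ we minimize $\E_{B_{j+1}}$ among the functions equal to $v_{-\lambda_0}$ outside $B_j$. The energy is lower semicontinuous under a.e.\ convergence. Take competitors $w_i$ whose energy is within $2^{-i}$ of the infimum. By \eqref{SUB}, the energy of $w_i\vee\dots\vee w_m$ is within $2^{1-i}$ of the infimum. Letting $m\to\infty$ and then $i\to\infty$, we see that $\limsup_iw_i$ is a minimizer.

We claim that every minimizer $u_j$ satisfies
\begin{equation}\label{BETWEEN}
v_{-\lambda_0}\le u_j\le v_{\lambda_0}.
\end{equation}
We prove the upper bound. The lower one follows in the same way after exchanging $y$ and $z$ and changing sign, since we only use that the exterior datum lies between the two barriers.

Let $\lambda^*$ be the least $\lambda\ge\lambda_0$ with $u_j\le v_\lambda$, and suppose that $\lambda^*>\lambda_0$. For $\lambda$ slightly less than $\lambda^*$, the set $\{u_j>v_\lambda\}\subset B_j$ has positive measure. It consists of points $x+t\nu(x)$ with $f(x)=-\lambda$ and $-\tau<t\le0$, where $\tau\to0$ as $\lambda\to\lambda^*$. By \eqref{STRICT} and compactness, $J(x,t+\frac12)<J(x,t-\frac12)$ at these points if $\tau$ is small.

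We apply \eqref{COMP} to $u_j$ and $v_\lambda$, and use \eqref{SLICE} along the normal lines, where it is an equality for $v_\lambda$. Writing $s:=u_j(x+t\nu(x))>-1$, we find that the integral over these pairs $(x,t)$ of
\[
J(x,t-\tfrac12)(1+s)^p+J(x,t)W(s)+J(x,t+\tfrac12)\big((1-s)^p-2^p\big)
\]
is nonpositive. By \eqref{STEEP2}, however, this expression is at least
\[
\big(J(x,t-\tfrac12)-J(x,t+\tfrac12)\big)(1+s)^p>0.
\]
This contradiction proves \eqref{BETWEEN}.

\medskip\noindent{\bf Step 3: passage to the limit.}
By \eqref{BETWEEN}, $u_{j+1}\wedge u_j$ is a competitor in $B_j$. By \eqref{SUB}, $u_{j+1}\vee u_j$ is then a minimizer in $B_{j+1}$. So we may choose the minimizers inductively with $u_j\le u_{j+1}$. Let $u$ be their limit.

Let $w=u$ outside $B_R$, and let $w_j$ be equal to $w$ in $B_{R+2}$ and to $u_j$ elsewhere. If $|x|\ge R+1$, then $u_j\le w_j\le u$ in $B(x)$. Since $\sup_{B(x)}u_j\to\sup_{B(x)}u$, this implies $\limsup_j\big(e(w_j)-e(u_j)\big)(x)\le0$ a.e.\ outside $B_{R+1}$. The minimality of $u_j$ and the lower semicontinuity of the energy give
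\[
\E_{B_{R+1}}(u)\le\liminf_{j\to\infty}\E_{B_{R+1}}(u_j)\le\E_{B_{R+1}}(w).
\]
Thus $u$ is a local minimizer. By \eqref{BETWEEN}, $u(Rx)\to\sgn(|y|-|z|)$ a.e.\ as $R\to\infty$, so $u$ is not a function of one variable.\qed

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Ba} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported 1 (1988), 1--56.

\bibitem{BKLMP} M. Barchiesi, S. H. Kang, T. M. Le, M. Morini, M. Ponsiglione, \emph{A variational model for infinite perimeter segmentations based on Lipschitz level set functions: denoising while keeping finely oscillatory boundaries}, Multiscale Model. Simul. 8 (2010), 1715--1741.

\bibitem{BDG} E. Bombieri, E. De Giorgi, E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969), 243--268.

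\bibitem{CC} L. Caffarelli, A. C\'ordoba, \emph{Uniform convergence of a singular perturbation problem}, Comm. Pure Appl. Math. 48 (1995), 1--12.

\bibitem{CDNV} A. Cesaroni, S. Dipierro, M. Novaga, E. Valdinoci, \emph{Heteroclinic connections and Dirichlet problems for a nonlocal functional of oscillation type}, arXiv:1811.07621.

\bibitem{CDNV2} A. Cesaroni, S. Dipierro, M. Novaga, E. Valdinoci, \emph{Minimizers for nonlocal perimeters of Minkowski type}, arXiv:1704.03195.

\bibitem{CDNV3} A. Cesaroni, S. Dipierro, M. Novaga, E. Valdinoci, \emph{Minimizers of the $p$-oscillation functional}, arXiv:1803.01371.

\bibitem{CMP} A. Chambolle, M. Morini, M. Ponsiglione, \emph{A nonlocal mean curvature flow and its semi-implicit time-discrete approximation}, SIAM J. Math. Anal. 44 (2012), 4048--4077.

\bibitem{CL} L. Chen, J. Lan, \emph{A $C^2$-perturbative Bernstein theorem for anisotropic entire minimal graphs}, arXiv:2608.29117.

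\bibitem{DG} E. De Giorgi, \emph{Convergence problems for functionals and operators}, in: Recent Methods in Nonlinear Analysis (Rome, 1978), Pitagora, 1979, 131--188.

\bibitem{DP} G. De Philippis, E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009), 233--241.

\bibitem{DSV} S. Dipierro, J. Serra, E. Valdinoci, \emph{Improvement of flatness for nonlocal phase transitions}, arXiv:1611.10105.

\bibitem{Gi} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

\bibitem{LWW} Y. Liu, K. Wang, J. Wei, \emph{Global minimizers of the Allen-Cahn equation in dimension $n\ge8$}, J. Math. Pures Appl. 108 (2017), 818--840.

\bibitem{Mo} L. Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987), 123--142.

\bibitem{OAI} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint, 2026, github.com/openai/math.

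\bibitem{S1} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009), 41--78.

\bibitem{S2} O. Savin, \emph{Some remarks on the classification of global solutions with asymptotically flat level sets}, arXiv:1610.03448.

\bibitem{S3} O. Savin, \emph{Rigidity of minimizers in nonlocal phase transitions}, arXiv:1610.09295.

\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

\bibitem{VSS} E. Valdinoci, B. Sciunzi, O. Savin, \emph{Flat level set regularity of $p$-Laplace phase transitions}, Mem. Amer. Math. Soc. 182 (2006), no. 858.

\bibitem{Wa} K. Wang, \emph{A new proof of Savin's theorem on Allen-Cahn equations}, arXiv:1401.6480.

\end{thebibliography}

\end{document}
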